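\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm,times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title[The smallest singular sets of Euler flows]{On the smallest singular sets of non-conservative Euler flows}
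\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A weak solution to the Euler equations of class $C^\beta$, $0<\beta<\frac13$, conserves energy unless its singular set has dimension at least $n+\frac{2\beta}{1-\beta}$ in space-time and at least $\frac{2\beta}{1-\beta}$ in time. We show that both bounds are attained, for every such $\beta$ and in every space dimension $n\geq2$. This proves a conjecture of De Rosa and Haffter. Any two smooth flows with the same momentum can be joined by a $C^\beta$ solution which is $C^\infty$ outside a compact set of times of dimension $\frac{2\beta}{1-\beta}$, and by a continuous solution for which that set has dimension zero. The same solutions settle the question in the classes $L^q_tB^s_{3,\infty}$, $q>3$, and have exactly the scaling exponents of the $\beta$-model of intermittency at all orders $q\geq3$.
\end{abstract}

\maketitle

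\section{Introduction}

We are concerned with weak solutions of the incompressible Euler equations
\begin{align}
\p_t u+(u\cdot\n)u&=-\n p, \label{euler}\\
\n\cdot u&=0, \label{divfree}
\end{align}
on the torus $\T^n=(\mathbb{R}/2\pi\mathbb{Z})^n$, $n\geq2$. Along a smooth solution the energy
$$
E(t)=\int_{\T^n}|u(x,t)|^2\,dx
$$
is constant. Onsager \cite{Onsager} predicted that this remains so for solutions of H\"older class $C^\beta$ with $\beta>\frac13$, and may fail for rougher ones. The first statement was proved in \cite{Eyink,CET} and refined in \cite{DR,CCFS}. The second was proved by Isett \cite{Isett} for $n=3$, see also \cite{BDSV}, and by Giri and Radu \cite{GR} for $n=2$, using the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}. A recent account of the subject is \cite{Drivas}.

Turbulent dissipation is intermittent, and the fractal models of turbulence \cite{FSN} place it on a set of less than full dimension. One is thus led to ask how small the singular set of a flow can be if the energy law is to fail. Caflisch, Klapper and Steele \cite{CKS} gave conditions for conservation which trade the H\"older exponent against the codimension of the singular set. Shvydkoy \cite{Shv} found Onsager-critical conditions for singular sets lying on moving manifolds, and showed that hypersurfaces with one-sided traces, such as vortex sheets, absorb no energy; see \cite{DIN} for rectifiable sets. For arbitrary closed sets the known bounds involve the number
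\begin{equation}\label{gamma}
\gamma(\beta)=\frac{2\beta}{1-\beta}.
\end{equation}
Isett \cite{IsettTime} showed that the energy of a $C^\beta$ solution is H\"older continuous with this exponent. De Rosa and Haffter \cite{DH} deduced that the singular times of a non-conservative $C^\beta$ solution have Hausdorff dimension at least $\gamma(\beta)$. In space-time the corresponding bound is $n+\gamma(\beta)$, by the work of De Rosa and Isett \cite{DI} and of De Rosa, Drivas, Inversi and Isett \cite{DDII}.

It was conjectured in \cite{DH} that the bound $\gamma(\beta)$ is sharp. The solutions constructed there, for $n=3$, are smooth outside a set of times of dimension at most $\frac12+\frac12\gamma(\beta')$, where $\beta'>\beta$. To our knowledge this is the best previous result for H\"older solutions. It stays above $\frac12$ however small $\beta$ is. Cheskidov and Luo \cite{CL} reach arbitrarily small positive dimension, but in classes which bound neither the velocity nor the energy uniformly in time.

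In this paper we prove the conjecture, with no loss in either exponent and for all $n\geq2$. Given $0<\beta<\frac13$, any two smooth flows with the same momentum are joined by a $C^\beta$ solution which is $C^\infty$ outside a compact set of times of dimension $\gamma(\beta)$ (see Theorem \ref{T:main}). If the two flows have different energies, the singular set of this solution has dimension exactly $n+\gamma(\beta)$. For $\beta=0$ we get a continuous solution whose singular times have dimension zero. Its singular set has no larger dimension than the surface swept out by a vortex sheet, and yet its energy changes. In Section \ref{S:inter} we deduce the sharp dimension in the classes $L^q_tB^s_{3,\infty}$ and compute the scaling exponents of our solutions.

The number \eqref{gamma} has a simple meaning. A wave of frequency $\la$ and amplitude $\la^{-\beta}$ carries energy $\la^{-2\beta}$ and turns over in time $\la^{\beta-1}$. To change the energy by a fixed amount, this frequency must be active on some $\la^{2\beta}$ time intervals of length $\la^{\beta-1}$. A sharp construction can afford essentially no more. In the existing H\"older schemes a wave produces an error throughout its life, and the next generation of waves is active for all that time. We instead let the wave solve the full nonlinear equations, to a very high order, for as long as it lives. The next generation is then needed only to switch it on and off. The wave may well be unstable, so it has to be reset about once per turnover time. These resets are so small that they can be left to a far higher frequency, where they do not affect the dimension.

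Several ingredients have a history. The use of exact solutions on short time intervals, compared through their vector potentials, is Isett's gluing technique \cite{Isett,BDSV}. It was first used to obtain intervals of regularity by Buckmaster, Colombo and Vicol \cite{BCV}. Separating waves of different directions in time, and removing the remaining low-frequency error in a bounded number of steps, are ideas of Giri and Radu \cite{GR}, with a precursor in \cite{CL}. Expansions for strong oscillations with one phase go back to McLaughlin, Papanicolaou and Pironneau \cite{MPP}, and were carried to all orders by Cheverry \cite{Cheverry}. The new point is to use such an expansion as the building block of the iteration, with two kinds of error which are passed to two different frequencies. The construction relies only on Schauder estimates and classical local existence.

Two limitations should be mentioned. The energy of our solutions is not monotone. By weak-strong uniqueness \cite{BDS}, a solution which departs from a smooth flow must at some time exceed the energy of that flow. Also, our singular sets are thin in time and not in space. We do not decide whether energy can be lost at a single singular time (see \cite{LS}), or on a singular set all of whose time slices are small.

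\section{Weak solutions and singular sets}\label{S:sing}

\begin{definition}
A divergence-free field $u\in C_w([0,T];L^2(\T^n))$ is a weak solution of \eqref{euler}, \eqref{divfree} if
$$
\int_0^T\int_{\T^n}\big(u\cdot\p_t\psi+(u\otimes u):\n\psi\big)\,dx\,dt=0
$$
for all divergence-free $\psi\in C_0^\infty(\T^n\times(0,T))$. Its pressure is $p=-\Delta^{-1}\diver\diver(u\otimes u)$.
\end{definition}

We write $\|\cdot\|_q$ for the norm of $L^q(\T^n)$, and $f_\ell$ for the standard mollification of $f$ in space at scale $\ell$. We put $\delta_yf=f(\cdot+y)-f$. The divergence of a matrix field is $(\diver G)_i=\p_jG_{ij}$. The following notion is taken from \cite{Shv}.

\begin{definition}
A point of $\T^n\times[0,T]$ is regular for $u$ if there is a smooth function $\varphi$, equal to $1$ near that point, such that $\varphi u\in L^3$ and
$$
\lim_{y\to0}\frac1{|y|}\int_0^T\|\delta_y(\varphi u)\|_3^3\,dt=0.
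$$
The remaining points form the singular set $S$. Its projection $\Sigma\subset[0,T]$ is the set of singular times.
\end{definition}

Both sets are compact. If $u\in L^3(\T^n\times[0,T])$, then by \cite[Lemma 2.3]{Shv} the distribution
$$
\cD=\p_t\frac{|u|^2}2+\diver\Big(\Big(\frac{|u|^2}2+p\Big)u\Big)
$$
is supported in $S$, and $E$ is locally constant outside $\Sigma$. A point near which $u$ is smooth is regular. The lower bounds below are for $S$ and $\Sigma$, while our construction gives smoothness off the exceptional set. So the results hold for either notion of singularity.

For $0\leq\beta<\frac13$ and $1\leq q\leq\infty$ we denote
\begin{equation}\label{sq}
s_q(\beta)=\beta+\frac{1-3\beta}{q}.
\end{equation}

\begin{lemma}\label{L:cons}
Let $u$ be a weak solution, $0<\beta<\frac13$, and $\gamma=\gamma(\beta)$.
\begin{itemize}
\item[1)] If $u\in L^\infty_tC^\beta_x$ and $\cH^{n+\gamma}(S)=0$, then $\cD=0$.
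\item[2)] If $u\in L^q_tB^{s_q(\beta)}_{3,\infty}$ for some $3<q\leq\infty$ and $\cH^\gamma(\Sigma)=0$, then $E$ is constant on $[0,T]\setminus\Sigma$.
\end{itemize}
\end{lemma}

Part 1) is a consequence of \cite{DDII}. Part 2) is a variant of the argument of \cite{IsettTime,DH}, where $q=\infty$. We include the short proofs.

\begin{proof}
1) Put $w=u-u_\ell$ and $R=u_\ell\otimes u_\ell-(u\otimes u)_\ell$. The field $u_\ell$ is Lipschitz in space-time and solves the Euler equations with the force $\diver R$. Expanding $|w|^2$ we obtain the identity of \cite{DDII}:
$$
\cD=\p_t\frac{|w|^2}2+\diver\Big(\frac{|w|^2}2u+(p-p_\ell)w\Big)+(w\otimes w):\n u_\ell+w\cdot\diver R.
$$
By the Schauder estimates and the commutator estimate of \cite{CET},
$$
|w|+|p-p_\ell|\lesssim\ell^\beta,\qquad|\n u_\ell|\lesssim\ell^{\beta-1},\qquad|\n R|\lesssim\ell^{2\beta-1}.
$$
Suppose $\varphi$ is supported in a space-time ball of radius $2r$ and has Lipschitz constant $\lesssim1/r$. Choosing $\ell=r^{1/(1-\beta)}$ we get
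\begin{equation}\label{ball}
|\cD(\varphi)|\lesssim r^n\ell^{2\beta}+r^{n+1}\ell^{3\beta-1}\lesssim r^{n+\gamma}.
\end{equation}
Now let $\varphi$ be any test function. Cover $S\cap\supp\varphi$ by finitely many open balls $B_i$ of radii $r_1\geq r_2\geq\dots$, with $\sum r_i^{n+\gamma}$ as small as we wish. Let $0\leq\psi_i\leq1$ be $r_i^{-1}$-Lipschitz, equal to $1$ on $B_i$ and to $0$ outside $2B_i$, and let $\psi_0=0$. The functions
$$
\varphi_i=\varphi\,\big(\max_{j\leq i}\psi_j-\max_{j<i}\psi_j\big)
$$
satisfy \eqref{ball} with $r=r_i$, and the support of $\varphi-\sum\varphi_i$ misses $S$. Hence $\cD(\varphi)=0$.

2) Let $s=s_q(\beta)$ and $f(t)=\sup_y|y|^{-s}\|\delta_yu(t)\|_3$, so that $f\in L^q(0,T)$. The energy $E_\ell$ of $u_\ell$ satisfies $|E-E_\ell|\lesssim\ell^{2s}f^2$ and $|E_\ell'|\lesssim\ell^{3s-1}f^3$, see \cite{CET}. For an interval $I$ put $A=|I|^{-1/q}\|f\|_{L^q(I)}$ and take $\ell=(|I|A)^{1/(1-s)}$. Then
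\begin{align*}
\frac1{|I|^2}\int_I\int_I|E(t)-E(t')|\,dt\,dt'&\lesssim\ell^{2s}A^2+\ell^{3s-1}|I|A^3\\
&\lesssim\|f\|_{L^q(I)}^{2/(1-s)}|I|^{\gamma(1-\rho)},
\end{align*}
where $\rho=\frac{2}{q(1-s)}<1$. Suppose the endpoints of $I$ are not in $\Sigma$. Halving $I$ repeatedly towards each endpoint and summing a geometric series, we see that the increment of $E$ across $I$ obeys the same bound.

Let $t'<t''$ lie outside $\Sigma$. Cover $\Sigma\cap[t',t'']$ by finitely many open intervals $I_i\subset(t',t'')$ with $\sum|I_i|^\gamma$ small. Since $\gamma<1$, we may merge those that overlap, and then no endpoint is in $\Sigma$. By H\"older's inequality,
$$
|E(t'')-E(t')|\lesssim\|f\|_{L^q(0,T)}^{2/(1-s)}\Big(\sum|I_i|^\gamma\Big)^{1-\rho},
$$
which is arbitrarily small.
\end{proof}

\section{Singular sets of least dimension}\label{S:main}

We now state the main result. By $C^0$ we mean the class of continuous functions.

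\begin{theorem}\label{T:main}
Let $n\geq2$, $0\leq\beta<\frac13$ and $0<t'<t''<T$. Let $u^-$, $u^+$ be smooth solutions of the Euler equations on $\T^n\times[0,T]$ with the same spatial mean. Then there are a weak solution $u\in C^\beta(\T^n\times[0,T])$ and a compact set $\cC\subset[t',t'']$ such that
\begin{itemize}
\item[(a)] $u=u^-$ for $t\leq t'$, and $u=u^+$ for $t\geq t''$;
\item[(b)] $u$ is $C^\infty$ on $\T^n\times([0,T]\setminus\cC)$;
\item[(c)] the upper box dimension of $\cC$ is at most $\gamma(\beta)$;
\item[(d)] $u\in L^q_tC^s_x$ for all $1\leq q<\infty$ and $0<s<s_q(\beta)$.
\end{itemize}
If $\beta>0$ and the energies of $u^-$ and $u^+$ differ, then
\begin{equation}\label{exact}
\dim_H\Sigma=\dim_H\cC=\frac{2\beta}{1-\beta},\qquad\dim_HS=n+\frac{2\beta}{1-\beta}.
\end{equation}
\end{theorem}

Since $S\subset\T^n\times\cC$, the equalities \eqref{exact} follow from (c) and Lemma \ref{L:cons}. By Galilean invariance we may assume that $u^\pm$ have mean zero. All velocity fields below are divergence-free and have mean zero, unless stated otherwise. We denote by $\PP$ the orthogonal projection onto such fields.

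\subsection{Broken solutions}
The solution will be a limit of fields which solve the equations exactly, except at finitely many instants.

\begin{definition}
A \emph{broken solution} is a field $u$ on $\T^n\times[0,T]$, right-continuous in time, together with a finite subset of $(0,T)$ whose points are called \emph{jumps}. On each of the intervals into which the jumps divide $[0,T]$, the field solves the Euler equations and extends smoothly to the closed interval. At a jump $t_0$ we put $[u](t_0)=u(t_0)-u(t_0-)$, which is allowed to vanish.
\end{definition}

We measure jumps by the potential $(\Psi z)_{ij}=\p_j\Delta^{-1}z_i$. For a velocity field $z$,
\begin{equation}\label{pot}
z=\diver\Psi z=\diver\big(\Psi z\pm(\Psi z)^T\big).
\end{equation}
Given $0<\eta\leq(1-3\beta)/9$, we set
$$
h=\beta+\eta,\qquad\e=\eta^2,\qquad N=3(n+2),\qquad K=K_\eta=\lceil N/\e\rceil,
$$
so that $1-3h\geq6\eta$. For $\la>1$ we set
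\begin{equation}\label{taug}
\tau(\la)=\la^{h-1-2\e},\qquad g(\la)=\la^{-1-h-2h\eta-2\e}.
\end{equation}

\begin{definition}\label{D:type}
A jump $t_0$ of a broken solution $u$ is of \emph{type} $(\eta,\la)$, with \emph{window} $J=[t_0,t_0+\tau(\la)]\subset(0,T)$, if
\begin{itemize}
\item[1)] $J$ contains no other jump;
\item[2)] $\|\n^ku(t)\|_\infty\leq\la^{k-h}$ for $1\leq k\leq K$ and $t\in J$, and the same holds for $u(t_0-)$;
\item[3)] $\|\Psi[u](t_0)\|_\infty\leq g(\la)$.
\end{itemize}
We call $\la$ the frequency of the jump.
\end{definition}

The following lemma is the heart of the paper. It is proved in Sections \ref{S:wave} and \ref{S:split}.

\begin{lemma}\label{L:split}
For each $\eta$ as above there are constants $\la_\eta\geq4^{1/\e}$ and $C_k$, $k\geq1$, with the following property. Let a broken solution $u$ have a jump $t_0$ of type $(\eta,\la)$ with window $J$, where $\la\geq\la_\eta$. Put $\La=\la^{1+\eta}$. Then there is a broken solution $\tilde u$, equal to $u$ outside an interval $[t_0,t_*)\subset J$ and with the same jumps outside $J$, such that
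\begin{itemize}
\item[(a)] $\tilde u$ has at most $\la^\eta$ jumps in $J$. They fall into two groups: at most $\la^{2h\eta+6\e}$ jumps of type $(\eta,\La)$, and the rest of type $(\eta,\la^2)$. Their windows are disjoint and lie in $J$;
\item[(b)] $\|\tilde u(t)-u(t)\|_{C^s}\leq\la^\e\La^{s-h}$ for all $t$ and $0\leq s\leq1$;
\item[(c)] $\|\n^k\tilde u(t)\|_\infty\leq C_k\La^{k-h-\e/2}$ for all $k\geq1$ and $t\in[t_0,t_*)$.
\end{itemize}
\end{lemma}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $u_0$ be equal to $u^-$ for $t<t'$ and to $u^+$ for $t\geq t'$, and let $\eta_0=(1-3\beta)/9$. The statement is invariant under the scaling $u\mapsto\rho u(x,\rho t)$. Taking $\rho$ small, we may assume that the only jump of $u_0$ is of type $(\eta_0,\la_{\eta_0})$, with window in $[t',t'')$.

We construct broken solutions $u_j$ and a non-increasing sequence $\eta_j\to0$. The jumps of $u_j$ will have disjoint windows, and each will be assigned a type $(\eta_j,\la)$ with
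\begin{equation}\label{ind}
\la\geq\la_{\eta_j},\qquad\la^{\eta_j}\geq4^j.
\end{equation}
To obtain $u_{j+1}$ we apply Lemma \ref{L:split} to every jump of $u_j$. We call the resulting jumps its children. If $\eta_{j+1}=\eta_j$, then \eqref{ind} persists, because $\La^\eta=\la^\eta\la^\e\geq4\la^\eta$.

We claim that after sufficiently many steps with a fixed $\eta$, starting from some $u_{j_0}$, the parameter can be replaced by $\eta/2$. The least frequency grows doubly exponentially in $j$, so \eqref{ind} eventually holds for $\eta/2$. Halving $\eta$ shortens the windows and increases $g(\la)$ and $\la^{k-h}$. It remains to check condition 2) of Definition \ref{D:type} for $K_\eta<k\leq K_{\eta/2}$. Consider a jump of $u_j$ of frequency $\la$. Each field entering that condition either comes from $u_{j_0}$, or was produced by Lemma \ref{L:split} at an ancestor, for which $\La\leq\la$. By part (c) of the lemma its $k$-th derivatives are bounded by
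$$
\max\Big\{\sup_t\|\n^ku_{j_0}(t)\|_\infty,\ C_k\la^{k-h-\e/2}\Big\}.
$$
This is at most $\la^{k-h}$ for all $k\leq K_{\eta/2}$ once $j$ is large. The claim follows. Halving $\eta$ infinitely often, we get $\eta_j\to0$.

For $d>2\beta$ let $\Theta_j(d)=\sum\la^{-d}$, where the sum is over the jumps of $u_j$. For large $j$ we have $d\geq2h+7\eta$, with $\eta=\eta_j$. Then the children of a jump of frequency $\la$ contribute to $\Theta_{j+1}(d)$ at most
$$
\big(\la^{2h\eta+6\e-\eta d}+\la^{\eta-d}\big)\la^{-d}\leq2\la^{-\e}\la^{-d}\leq\tfrac12\la^{-d}.
$$
Therefore
\begin{equation}\label{count}
\Theta_j(d)\leq C_d\,2^{-j}\qquad\text{for every }d>2\beta.
\end{equation}

By Lemma \ref{L:split}(b) and \eqref{ind}, in a window of frequency $\la$ we have
$$
\|u_{j+1}(t)-u_j(t)\|_{C^\beta}\leq\la^\e\La^{-\eta}=\la^{-\eta}\leq4^{-j}.
$$
So $u_j(t)\to u(t)$ in $C^\beta(\T^n)$, uniformly in $t$. Let $z=[u_j](t_0)$ at a jump of frequency $\la$. Mollifying at the scale $\ell=1/\la$ and using \eqref{pot}, we find
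$$
\|z\|_\infty\lesssim\ell\|\n z\|_\infty+\ell^{-1}\|\Psi z\|_\infty\lesssim\la^{-h}\leq4^{-j}.
$$
Thus $u$ is continuous. For a divergence-free test field $\psi$,
$$
\Big|\iint u_j\cdot\p_t\psi+(u_j\otimes u_j):\n\psi\Big|=\Big|\sum_{t_0}\int\Psi[u_j](t_0):\n\psi(t_0)\Big|\lesssim\Theta_j(1),
$$
because $g(\la)\leq\la^{-1}$. By \eqref{count}, $u$ is a weak solution. If $\beta>0$, then $u\otimes u$ and $p$ belong to $L^\infty_tC^\beta_x$, so $\|\p_tu_\ell\|_\infty\lesssim\ell^{\beta-1}$. Taking $\ell=|t_1-t_2|$ gives $\|u(t_1)-u(t_2)\|_\infty\lesssim|t_1-t_2|^\beta$. Hence $u\in C^\beta(\T^n\times[0,T])$.

Let $\cC_j$ be the union of the windows of $u_j$. These compact sets decrease, and we put $\cC=\bigcap_j\cC_j$. Outside $\cC_j$ the field $u$ equals $u_j$ and is smooth. This proves (a) and (b).

To prove (c), fix $\gamma'>\gamma(\beta)$ and a small $r>0$. Each point of $\cC$ lies in a window of length at most $r$ whose parent has a window longer than $r$. The number of such windows is at most
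$$
\sum_j\ \sum_{\tau(\la)>r}\la^{\eta_j}\leq r^{-\gamma'}\sum_j\sum\la^{\eta_j-\gamma'(1-\beta-\eta_j)},
$$
where the inner sums are over jumps of $u_j$. The last exponent tends to $-\gamma'(1-\beta)<-2\beta$ as $j\to\infty$. So the double sum is finite by \eqref{count}, and (c) follows.

Finally, Lemma \ref{L:split}(b) gives
$$
\|u_{j+1}-u_j\|_{L^q_tC^s_x}^q\leq\sum\tau(\la)\,\la^{q\e}\La^{q(s-h)}.
$$
Here the exponent of $\la$ tends to $\beta-1+q(s-\beta)$, which is less than $-2\beta$ exactly when $s<s_q(\beta)$. By \eqref{count} these norms decay geometrically. This proves (d).
\end{proof}

\section{The life of a single wave}\label{S:wave}

In this section and the next, $\eta$ is fixed and $\la$ is large. We write $\tau=\tau(\la)$, $g=g(\la)$, and
$$
\La=\la^{1+\eta},\quad a=\La^{-h},\quad\ka=\la^{-\e},\quad\mu=\la^{1+\e},\quad\omega=\lceil\ka\La\rceil.
$$
The waves will have amplitude at most about $a$ and frequency $\omega$. They ride on a flow of frequency $\mu$. The small parameter is $\ka$. Comparing exponents, we find
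\begin{equation}\label{rel}
g=\tau a^2,\qquad\la^{1-h}\leq\frac\ka\tau\leq a\omega,\qquad\tau a\mu\leq\ka,\qquad\frac\mu\omega\leq\ka.
\end{equation}

\subsection{Slowly varying fields}
We consider functions of $(x,t)$, which may also depend on a fast variable $\theta\in\T^1$. They are defined on a time interval $I=[t_1,t_2]$ with $|I|\leq\tau$, and are smooth in $(x,\theta)$ and piecewise smooth in $t$. If $b$ is a power of $\la$, we write $f=\OO(b)$ to mean that
\begin{equation}\label{O}
\sup|\n^k\p_\theta^lf|\leq C_{k,l,\alpha}\,b\,\mu^k\la^\alpha\qquad\text{for all }k,l\geq0,\ \alpha>0.
\end{equation}
Here $\n$ acts on $x$ only. From now on all constants, including those implied by $\lesssim$, may depend on $n$, $\beta$, $\eta$, $\alpha$ and the order of differentiation. They never depend on $\la$ or on the solution $u$ in Lemma \ref{L:split}. Each rule below is applied a number of times which is independent of $\la$. Once \eqref{O} is known for one $\alpha$, it suffices to check it for any other $\alpha$ when $\la$ is large in terms of that $\alpha$.

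We use three standard facts. Given a velocity $v$, we write $D_t=\p_t+v\cdot\n$.

\smallskip
(F1) We have $\OO(b)\OO(b')=\OO(bb')$ and $\n\OO(b)=\OO(\mu b)$. The operators $\p_i\p_j\Delta^{-1}$, $\PP$ and $\Psi\diver$ preserve $\OO(b)$. Indeed, they are bounded on $C^\alpha$ for all $0<\alpha<1$. This is the reason for the factor $\la^\alpha$ in \eqref{O}.

\smallskip
(F2) Let $\n v=\OO(\ka/\tau)$ and $B=\OO(\ka/\tau)$. If
$$
D_tf=Bf+\OO(b/\tau),\qquad f(t_1)=\OO(b),
$$
then $f=\OO(b)$ on $I$. This follows by differentiating the equation, Gronwall's inequality, and induction on $k$.

\smallskip
(F3) Consider the Euler equations on $I$ with a mean-zero force $F$. For $0<\alpha<1$ put
$$
X_k=\|\n v(t_1)\|_{C^{k,\alpha}}+|I|\sup_I\|\n F\|_{C^{k,\alpha}}.
$$
If $|I|X_0\leq c(\alpha,n)$, then the solution exists on $I$ and $\|\n v\|_{C^{k,\alpha}}\lesssim X_k$ for all $k\geq0$. This is the classical local theory, cf.\ \cite[Proposition 3.1]{BDSV}. The bounds come from the Schauder and transport estimates applied to
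$$
D_t\n v=-(\n v)^2+\n^2\Delta^{-1}\tr(\n v)^2+\n\PP F.
$$
In particular, $\n v(t_1)=\OO(\ka/\tau)$ and $\n F=\OO(\ka/\tau^2)$ imply $\n v=\OO(\ka/\tau)$ on $I$.

\smallskip
The next lemma says that, to leading order, the potential of the difference of two flows accumulates the difference of their stresses along trajectories.

\begin{lemma}\label{L:comp}
Let $v$, $v'$ solve the Euler equations on $I$ with forces $\diver R$, $\diver R'$, and let $\n v,\n v'=\OO(\ka/\tau)$. Put $z=v'-v$. Suppose that
$$
z(t_1)=\diver G_1,\qquad G_1=\OO(b),\qquad R'-R=\OO(b/\tau).
$$
Then $\Psi z=\OO(b)$. Moreover,
\begin{equation}\label{lead}
z=\PP\diver\big(G^\flat+\OO(\ka b)\big),
\end{equation}
where $D_tG^\flat=R'-R$ and $G^\flat(t_1)=G_1$.
\end{lemma}

\begin{proof}
Let $\pi$ be the difference of the pressures, normalized to have mean zero. Since $\diver(v\cdot\n z)=\diver(z\cdot\n v)$, we have
\begin{align*}
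D_tz&=\diver(R'-R)-z\cdot\n v'-\n\pi,\\
\Delta\pi&=\diver\diver(R'-R)-\diver(z\cdot\n v+z\cdot\n v').
\end{align*}
Suppose we know that $\Psi z=\OO(b')$ for some $b'$. This holds with $b'=\ka/\tau$, since $z$ has mean zero. Put $b''=\max\{b,\ka b'\}$. The matrix $B=\Psi z-(\Psi z)^T$ is antisymmetric, so by \eqref{pot},
$$
(z\cdot\n v)_i=\p_j(B_{lj}\p_lv_i),
$$
and likewise for $v'$. Hence $-z\cdot\n v'=\diver H$ with $H=\OO(\ka b'/\tau)$, and $\pi=\OO(b''/\tau)$ by (F1). Define $G$ by
\begin{equation}\label{G}
D_tG_{ij}=G_{il}\p_lv_j+(R'-R+H-\pi\,\Id)_{ij},\qquad G(t_1)=G_1.
\end{equation}
Since $\diver v=0$, we have $\p_j(D_tG_{ij}-G_{il}\p_lv_j)=D_t\p_jG_{ij}$. Thus $D_t(\diver G-z)=0$, and $z=\diver G$. By (F2), $G=\OO(b'')$, and by (F1), $\Psi z=\OO(b'')$.

After a bounded number of such improvements we may take $b'=b$. Let $D_t\rho=\pi$, $\rho(t_1)=0$. Then \eqref{G} and (F2) give $G=G^\flat-\rho\,\Id+\OO(\ka b)$. Since $z=\PP z$ and $\PP\n\rho=0$, we obtain \eqref{lead}.
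\end{proof}

\subsection{The wave}
We denote by $\av{\cdot}$ the average in $\theta$. A \emph{profile} is a function $f(x,t,\theta)$ with $\av f=0$. Its antiderivative in $\theta$ with zero average is denoted by $\p_\theta^{-1}f$. In the next lemma $\zeta$ and $\xi_0$ are fixed nonzero integer vectors with $\zeta\cdot\xi_0=0$. The step function $\chi$ will serve to switch the wave on and off, and the constants do not depend on it.

\begin{lemma}\label{L:wave}
Let $\chi:I\to[0,1]$ be a step function. Let $v_1(x)$ be a velocity field with $\n v_1=\OO(\ka/\tau)$, and let $A(x)=\OO(b)$ be a scalar function, where $b\leq a$. Then there are velocity fields $v$, $W$ and a vector-valued profile $w$ on $I$, all continuous in time, with the following properties.
\begin{itemize}
\item[(a)] The field $v$ solves the Euler equations with the force $-\chi^2\diver\av{w\otimes w}$ and with $v(t_1)=v_1$. Moreover, $\n v=\OO(\ka/\tau)$ and
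$$
w=\OO(b),\quad D_tw=\OO(\ka b/\tau),\quad w(t_1)=\sqrt2A\zeta\cos\theta+\OO(\ka b).
$$
\item[(b)] For all $k\geq0$ and $\alpha>0$,
$$
\|\n^kW\|_\infty\lesssim a\omega^k\la^\alpha,\qquad\|\Psi W\|_\infty\lesssim a\omega^{-1}\la^\alpha.
$$
\item[(c)] Between the steps of $\chi$, the field $U=v+\chi W$ satisfies
$$
\|\PP(\p_tU+U\cdot\n U)\|_2\leq\la^{-N}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $m$ be a large integer, to be chosen at the end independently of $\la$. We call a quantity \emph{negligible} if it is $\OO(\ka^m\la^C)$ with $C$ independent of $m$. We use the same word for numbers.

\emph{Step 1: the profile equation.}
To any vector-valued profile $w=\OO(b)$ we associate several objects. Let $v=v[w]$ solve the Euler equations with the force $-\chi^2\diver\av{w\otimes w}$ and the datum $v_1$. The gradient of the force is $\OO(a^2\mu^2)$. So by \eqref{rel} and (F3), $v$ exists on $I$ and $\n v=\OO(\ka/\tau)$.

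Let the phase $\phi$ solve $D_t\phi=0$ with $\phi(t_1)=\xi_0\cdot x$, and put $\xi=\n\phi$. Then $\phi-\xi_0\cdot x$ is periodic and
\begin{equation}\label{xi}
D_t\xi_i=-\p_iv_j\,\xi_j.
\end{equation}
By (F2), $\xi=\xi_0+\OO(\ka)$. In particular $|\xi|\geq\frac12$ and $|\xi|^{-2}=\OO(1)$. Define
\begin{align*}
\Xi&=\xi+\omega^{-1}\p_\theta^{-1}\n,\\
\cN(w)&=w\cdot\n w-(\p_\theta^{-1}\diver w)\,\p_\theta w-\diver\av{w\otimes w}.
\end{align*}
The vector operator $\Xi$ acts on profiles and preserves their $\OO$-size. An integration by parts in $\theta$ shows that $\cN(w)$ is a profile. It is $\OO(b^2\mu)$, and hence $\OO(\ka b/\tau)$.

Since $\mu/\omega\leq\ka$, we can write $\Xi\cdot\Xi=|\xi|^2(1-\mathsf T)$, where the operator $\mathsf T$ gains a factor $\ka$ on profiles. Set
$$
Y=2w\cdot\n v+\chi\cN(w),\qquad P=-\sum_{i=0}^{m-1}\mathsf T^i\big(|\xi|^{-2}\,\Xi\cdot Y\big).
$$
Then $Y,P=\OO(\ka b/\tau)$, and
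\begin{equation}\label{press}
\Xi\cdot(Y+\Xi P)=|\xi|^2\,\mathsf T^m\big(|\xi|^{-2}\,\Xi\cdot Y\big)\quad\text{is negligible.}
\end{equation}
Finally, put
$$
\cF[w]=w\cdot\n v+\chi\cN(w)+\Xi P=\OO(\ka b/\tau).
$$
We want to solve $D_tw+\cF[w]=0$ up to a negligible error. No positive power of $\omega$ appears in this equation.

\emph{Step 2: dependence on $w$.}
Let $w,w'=\OO(b)$ and $w'-w=\OO(\rho b)$, where $\rho\leq1$ is a power of $\la$. Put $z=v[w']-v[w]$. Lemma \ref{L:comp} gives $\Psi z=\OO(\rho\tau b^2)$. By \eqref{pot} and \eqref{rel},
\begin{equation}\label{dv}
z=\OO\Big(\frac{\rho\ka^2}{\tau\mu}\Big).
\end{equation}
Subtracting the equations \eqref{xi} and using (F2), we get $\xi'-\xi=\OO(\rho)$. The same bound follows for $|\xi'|^{-2}-|\xi|^{-2}$.

Now $\cF[w]$ is a finite sum of expressions multilinear in $w$, $\n v$, $\xi$ and $|\xi|^{-2}$. We have bounded each of them using only the sizes $b$, $\ka/\tau$, $1$, $1$ of these four arguments. In passing from $w$ to $w'$, each argument changes by $\rho$ times its size. Hence
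\begin{equation}\label{dF}
\cF[w']-\cF[w]=\OO(\rho\ka b/\tau).
\end{equation}

\emph{Step 3: iteration.}
At time $t_1$ we have $\xi=\xi_0$, and the components of $\Xi$ commute. Therefore the profile
$$
w_{\rm in}=\frac{\sqrt2}{|\xi_0|^2}\big[\zeta\,(\xi_0\cdot\Xi)-\xi_0\,(\zeta\cdot\Xi)\big](A\cos\theta)=\sqrt2A\zeta\cos\theta+\OO(\ka b)
$$
satisfies $\Xi\cdot w_{\rm in}=0$. Let $w^0=0$, and define profiles $w^{j+1}$ by
$$
(\p_t+v[w^j]\cdot\n)w^{j+1}=-\cF[w^j],\qquad w^{j+1}(t_1)=w_{\rm in}.
$$
By (F2), each $w^j$ is $\OO(b)$. For $j\geq1$ the residual of $w^j$ is
\begin{align*}
r^j&=(\p_t+v[w^j]\cdot\n)w^j+\cF[w^j]\\
&=(v[w^j]-v[w^{j-1}])\cdot\n w^j+\cF[w^j]-\cF[w^{j-1}].
\end{align*}
Suppose that $w^j-w^{j-1}=\OO(\ka^{j-1}b)$, as is the case for $j=1$. By \eqref{dv} and \eqref{dF}, $r^j=\OO(\ka^jb/\tau)$. The difference $w^{j+1}-w^j$ vanishes at $t_1$ and is transported by $v[w^j]$ with the source $-r^j$. So it is $\OO(\ka^jb)$, and the induction continues.

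We take $w=w^m$, and let $v$, $\phi$, $\Xi$, $P$ be associated with it. Then
\begin{equation}\label{res}
D_tw+\cF[w]=r^m=\OO(\ka^mb/\tau),
\end{equation}
and (a) holds.

\emph{Step 4: incompressibility.}
From \eqref{xi} we get $\Xi_iD_t-D_t\Xi_i=\p_iv_j\,\Xi_j$. Since $\diver v=0$, we also have $\p_iv_j\,\Xi_jw_i=\Xi\cdot(w\cdot\n v)$. Thus, by \eqref{res},
$$
D_t(\Xi\cdot w)=\Xi\cdot(D_tw-w\cdot\n v)=\Xi\cdot r^m-\Xi\cdot(Y+\Xi P).
$$
The right hand side is negligible by \eqref{press}, and $\Xi\cdot w$ vanishes at $t_1$. By (F2), $\Xi\cdot w$ is negligible.

\emph{Step 5: substitution of the phase.}
Write $f^\phi(x,t)=f(x,t,\omega\phi(x,t))$. This function is periodic in $x$, because $\omega\xi_0\in\mathbb{Z}^n$. For a profile $f$ we have
\begin{equation}\label{subst}
D_t(f^\phi)=(D_tf)^\phi,\qquad\n(f^\phi)=\omega\,(\p_\theta\Xi f)^\phi.
\end{equation}
In particular, $f=\OO(b')$ implies $\|\n^k(f^\phi)\|_\infty\lesssim b'\omega^k\la^\alpha$. We define
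$$
W=\PP(w^\phi).
$$
The first bound in (b) follows from the Schauder estimates. For a scalar profile $f$, put $H=\omega^{-1}|\xi|^{-2}\xi\,\p_\theta^{-1}f$. Then
$$
f^\phi=\diver(H^\phi)-(\diver H)^\phi,
$$
and the profile $\diver H$ is smaller than $f$ by a factor $\ka$. Applying this $m$ times to each component of $w$, we obtain
$$
w^\phi=\diver(Q^\phi)+f^\phi,\qquad Q=\OO(b/\omega),\quad f=\OO(\ka^mb).
$$
For large $m$ this gives the second bound in (b). It also shows that the mean of $w^\phi$ is negligible.

The field $w^\phi-W$ is the sum of this mean and $\n\Delta^{-1}\diver(w^\phi)$. By \eqref{subst}, $\diver(w^\phi)=\omega(\p_\theta\,\Xi\cdot w)^\phi$. So Step 4 shows that $\|w^\phi-W\|_{C^1}$ is negligible.

It remains to prove (c). Since $\omega\,\xi\cdot w=\omega\,\Xi\cdot w-\p_\theta^{-1}\diver w$, we have
\begin{align*}
w^\phi\cdot\n(w^\phi)&=\big(w\cdot\n w+\omega(\xi\cdot w)\p_\theta w\big)^\phi\\
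&=\diver\av{w\otimes w}+\big(\cN(w)+\omega(\Xi\cdot w)\p_\theta w\big)^\phi.
\end{align*}
Let $V=v+\chi w^\phi$, and let $p$ be the pressure of $v$. The equation for $v$ and \eqref{res} give, between the steps of $\chi$,
$$
\p_tV+V\cdot\n V=-\n p-\chi(\Xi P)^\phi+\big(\chi r^m+\chi^2\omega(\Xi\cdot w)\p_\theta w\big)^\phi.
$$
By \eqref{subst}, $(\Xi P)^\phi$ is the gradient of $\omega^{-1}(\p_\theta^{-1}P)^\phi$. The supremum of the last term is negligible. Finally, $U=\PP V$, so $\PP\p_tU=\PP\p_tV$. Also $\|U-V\|_{C^1}$ is negligible, while $\|U\|_{C^1}+\|V\|_{C^1}\lesssim\la^2$. Therefore
$$
\|\PP(\p_tU+U\cdot\n U)\|_2\lesssim\ka^m\la^C,
$$
with $C$ independent of $m$. Fixing $m$ large and then taking $\la$ large, we obtain (c).
\end{proof}

\section{Splitting of a jump}\label{S:split}

We need an elementary decomposition of symmetric matrices. Let $Z$ consist of the $n^2$ vectors $e_i$ and $e_i\pm e_l$, $i<l$. Since $n\geq2$, each $\zeta\in Z$ is orthogonal to some nonzero integer vector. For a symmetric matrix $G$ put $L_{e_i}G=G_{ii}$ and $L_{e_i\pm e_l}G=\pm\frac12G_{il}$. Then
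\begin{equation}\label{dec}
G=\sum_{\zeta\in Z}(L_\zeta G)\,\zeta\otimes\zeta,\qquad\sum_{\zeta\in Z}\zeta\otimes\zeta=(2n-1)\Id.
\end{equation}

\begin{proof}[Proof of Lemma \ref{L:split}]
\emph{Step 1: smoothing.}
Let $\Pi$ be the Fourier multiplier with symbol $\varphi(\cdot/\mu)$, where $\varphi\in C_0^\infty(\mathbb{R}^n)$ is even and equals $1$ near the origin. Let $f$ be either $u(t_0)$ or $u(t_0-)$. By condition 2) of Definition \ref{D:type} and \eqref{rel},
\begin{equation}\label{smooth}
\n\Pi f=\OO(\ka/\tau),\qquad\|f-\Pi f\|_2\lesssim(\la/\mu)^K\leq\la^{-N}.
\end{equation}
Let $\bar u$ solve the Euler equations with $\bar u(t_0)=\Pi u(t_0)$. By (F3), it exists on $J$ and $\n\bar u=\OO(\ka/\tau)$. Since $\tau\|\n u\|_\infty\leq1$ on $J$, the energy estimate for the difference gives
\begin{equation}\label{target}
\|\bar u(t)-u(t)\|_2\lesssim\la^{-N},\qquad t\in J.
\end{equation}
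We will steer a flow $v$ from $v(t_0)=\Pi u(t_0-)$ towards $\bar u$. Put $z=v-\bar u$. By condition 3) of Definition \ref{D:type},
\begin{equation}\label{start}
\Psi z(t_0)=-\Pi\Psi[u](t_0)=\OO(g).
\end{equation}

\emph{Step 2: the time grid.}
Put
$$
\sigma=2\tau(\La),\qquad M=\lceil\la^{2h\eta+5\e}\rceil.
$$
We have $\sigma=2\tau\la^{-\eta(1-h+2\e)}$, and hence
\begin{equation}\label{onsager}
\frac{M\sigma}\tau\leq4\la^{-\eta(1-3h)+5\e}\leq4\ka.
\end{equation}
This is where the restriction $\beta<\frac13$ is essential. We call the times $t_0+i\sigma$ grid points, and the intervals between consecutive grid points cells. Let $\tau_0$ be the largest multiple of $\sigma$ such that $Kn^2\tau_0\leq\tau/2$. Then $\tau_0\gtrsim\tau$. Set $t_*=t_0+Kn^2\tau_0$.

We divide $[t_0,t_*]$ into $K$ \emph{rounds}, each made of $n^2$ intervals of length $\tau_0$. On the consecutive cells of each such interval, let the right-continuous step function $\chi$ take the values
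$$
0,\ \tfrac1M,\ \tfrac2M,\ \dots,\ 1,\ \dots,\ 1,\ \dots,\ \tfrac2M,\ \tfrac1M,\ 0.
$$
This is possible by \eqref{onsager}. Over each of these intervals,
\begin{equation}\label{chi}
\Big|\int\chi^2\,dt-\tau_0\Big|\leq2M\sigma\lesssim\ka\tau_0.
\end{equation}

\emph{Step 3: one round.}
Suppose that at the beginning $t_1$ of a round $[t_1,t_2]$ we have
\begin{equation}\label{round}
\n v(t_1)=\OO(\ka/\tau),\qquad\Psi z(t_1)=\OO(g_1),
\end{equation}
where $g_1=\ka^ig$ and $i\geq0$. We continue $v$ so that the same holds at $t_2$ with $\ka g_1$ in place of $g_1$.

Write $\bar D_t=\p_t+\bar u\cdot\n$. Let $G$ be the symmetric matrix field given by
$$
\bar D_tG=0,\qquad G(t_1)=\Psi z(t_1)+(\Psi z(t_1))^T.
$$
Then $z(t_1)=\diver G(t_1)$ and $G=\OO(g_1)$. With the constant $c=g_1+2\|G(t_1)\|_\infty$, define
$$
A_\zeta=\Big(\frac{c+L_\zeta G}{\tau_0}\Big)^{1/2},\qquad\zeta\in Z.
$$
The numerator is $\OO(g_1)$ and is at least $g_1$. By the chain rule,
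$$
A_\zeta=\OO(b),\qquad b=(g_1/\tau)^{1/2}\leq a.
$$
Also $\bar D_tA_\zeta=0$.

Label the $n^2$ intervals of the round as $I_\zeta$, $\zeta\in Z$. We apply Lemma \ref{L:wave} on them one after another. On $I_\zeta$ we take for $A$ and $v_1$ the values of $A_\zeta$ and $v$ at the left endpoint. This defines $v$, $w$ and $W$ on the round. The field $v$ is continuous in time, satisfies $\n v=\OO(\ka/\tau)$, and is driven by the stress $-\chi^2\av{w\otimes w}=\OO(g_1/\tau)$.

Lemma \ref{L:comp}, applied to the pair $\bar u$, $v$, gives
\begin{equation}\label{zsize}
z=\OO(\mu g_1),\qquad z=\PP\diver\big(G^\flat+\OO(\ka g_1)\big),
\end{equation}
where $\bar D_tG^\flat=-\chi^2\av{w\otimes w}$ and $G^\flat(t_1)=G(t_1)$. By \eqref{rel}, $\mu^2g_1\leq\ka^2/\tau$. So on $I_\zeta$,
$$
\bar D_t\big(w-\sqrt2A_\zeta\zeta\cos\theta\big)=D_tw-z\cdot\n w=\OO(\ka b/\tau).
$$
By (F2), $w=\sqrt2A_\zeta\zeta\cos\theta+\OO(\ka b)$ on $I_\zeta$, and therefore
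$$
\av{w\otimes w}=A_\zeta^2\,\zeta\otimes\zeta+\OO(\ka g_1/\tau).
$$
The functions $G$ and $A_\zeta$ are constant along the trajectories of $\bar u$. Using (F2), \eqref{chi} and \eqref{dec}, we find at time $t_2$ that
\begin{align*}
G^\flat&=G-\sum_\zeta\Big(\int_{I_\zeta}\chi^2\,dt\Big)A_\zeta^2\,\zeta\otimes\zeta+\OO(\ka g_1)\\
&=G-\sum_\zeta(c+L_\zeta G)\,\zeta\otimes\zeta+\OO(\ka g_1)=-(2n-1)c\,\Id+\OO(\ka g_1).
\end{align*}
A constant matrix has zero divergence. So \eqref{zsize} and (F1) give $\Psi z(t_2)=\OO(\ka g_1)$, as required.

By \eqref{smooth} and \eqref{start}, the hypothesis \eqref{round} holds for the first round with $g_1=g$. Note that $\mu g\leq\ka a$ and $\ka^K\leq\la^{-N}$. After $K$ rounds we thus have
\begin{equation}\label{end}
\sup_{[t_0,t_*]}\|v-\bar u\|_\infty\lesssim a,\qquad\|v(t_*)-\bar u(t_*)\|_2\lesssim\la^{-N}.
\end{equation}

\emph{Step 4: exact solutions.}
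The field $U=v+\chi W$ is now defined on $[t_0,t_*]$, and it equals $v$ on the first and last cells. It is continuous in time except at the steps of $\chi$, where it jumps by $\pm W/M$. By Lemma \ref{L:wave} and \eqref{rel},
$$
\|\n^kU\|_\infty\lesssim a\omega^k\la^\alpha,\qquad k\geq1.
$$
On each cell in $[t_0,t_*)$, let $\tilde u$ be the solution of the unforced Euler equations which agrees with $U$ at the left endpoint. Elsewhere put $\tilde u=u$. We have $\sigma a\omega\lesssim\ka^3$. So (F3), with $\alpha$ small, shows that $\tilde u$ exists on each closed cell and
$$
\|\n^k\tilde u\|_\infty\lesssim a\omega^k\la^\alpha\lesssim\La^{k-h}\la^{\alpha-\e},\qquad k\geq1.
$$
Since $\La^{1/2}\leq\la^{2/3}$, this proves (c). By Lemma \ref{L:wave}(c), inside each cell
$$
\frac d{dt}\|\tilde u-U\|_2\leq\|\n U\|_\infty\|\tilde u-U\|_2+\la^{-N}.
$$
As $\sigma\|\n U\|_\infty\leq1$, we conclude that
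\begin{equation}\label{shadow}
\|\tilde u-U\|_2\lesssim\la^{-N}\qquad\text{on }[t_0,t_*).
\end{equation}

Each difference $f$ estimated in $L^2$ in \eqref{smooth}, \eqref{target}, \eqref{end} and \eqref{shadow} has mean zero and satisfies $\|\n f\|_\infty\lesssim\la^2$. Since $N=3(n+2)$ and $\Psi$ has an integrable kernel, interpolation gives
\begin{equation}\label{tiny}
\|\Psi f\|_\infty\lesssim\|f\|_\infty\lesssim\|f\|_2^{\frac2{n+2}}\|\n f\|_\infty^{\frac n{n+2}}\lesssim\la^{-4}.
\end{equation}
On $[t_0,t_*)$ we write
$$
\tilde u-u=(\tilde u-U)+\chi W+(v-\bar u)+(\bar u-u).
$$
This shows that $\|\tilde u-u\|_\infty\lesssim\La^{-h}\la^\alpha$. Also $\|\n(\tilde u-u)\|_\infty\lesssim\La^{1-h}$. Interpolating, with $\alpha<\e$ and $\la$ large, we obtain (b).

\emph{Step 5: the new jumps.}
The jumps of $\tilde u$ in $J$ are the grid points in $[t_0,t_*]$. Their number is at most $1+\tau/(2\sigma)\leq\la^\eta$. Windows of length at most $\tau(\La)=\sigma/2$ starting at these points are disjoint and lie in $J$. By (c) and the hypothesis on $u$, condition 2) of Definition \ref{D:type} holds at all of them with frequency $\La$ if $\la$ is large. It then also holds with frequency $\la^2$. It remains to check condition 3).

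At a grid point where $\chi$ has no step, including $t_0$ and $t_*$, the field $[\tilde u]$ is a sum of at most three of the differences in \eqref{tiny}. Hence
$$
\|\Psi[\tilde u]\|_\infty\lesssim\la^{-4}.
$$
Since $g(\la^2)\geq\la^{-3}$, such a jump is of type $(\eta,\la^2)$.

The number of steps of $\chi$ is $2MKn^2\leq\la^{2h\eta+6\e}$. At each of them, Lemma \ref{L:wave}(b) gives
$$
\|\Psi[\tilde u]\|_\infty\lesssim\frac{a\la^\alpha}{\omega M}+\la^{-4}\lesssim\La^{-1-h}\la^{-2h\eta-4\e+\alpha}.
$$
On the other hand,
$$
g(\La)=\La^{-1-h}\la^{-(1+\eta)(2h\eta+2\e)}\geq\La^{-1-h}\la^{-2h\eta-3\e}.
$$
Taking $\alpha<\e$ and $\la$ large, we see that these jumps are of type $(\eta,\La)$. This proves (a), and completes the proofs of Lemma \ref{L:split} and Theorem \ref{T:main}.
\end{proof}

\section{Intermittency}\label{S:inter}

Part (d) of Theorem \ref{T:main} matches part 2) of Lemma \ref{L:cons} for every $q>3$. We can therefore find the least size of the set of singular times in a two-parameter family of classes. We call a solution non-conservative if its energy is not almost everywhere equal to a constant.

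\begin{corollary}\label{C:dim}
Let $n\geq2$, $3<q\leq\infty$ and $0<s<\frac13$. The infimum of $\dim_H\Sigma$ over all non-conservative weak solutions in $L^q_tB^s_{3,\infty}$ is
$$
\max\Big\{0,\ \frac{2(s-1/q)}{1-s-2/q}\Big\}.
$$
It is unchanged if we admit only continuous solutions in $L^q_tC^s_x$ and replace $\Sigma$ by the set of times near which $u$ is not $C^\infty$.
\end{corollary}

\begin{proof}
The function $\beta\mapsto s_q(\beta)$ maps $[0,\frac13)$ increasingly onto $[\frac1q,\frac13)$. Define $\beta$ by $s_q(\beta)=\max\{s,1/q\}$. Then the displayed number is $\gamma(\beta)$. The lower bound is trivial if $\beta=0$, and follows from Lemma \ref{L:cons} otherwise. For the upper bound, take for $u^-$ a nonzero steady shear flow of mean zero, and $u^+=0$. Apply Theorem \ref{T:main} with $\beta'>\beta$, and let $\beta'\to\beta$.
\end{proof}

The scaling exponents of a flow may be defined as
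$$
\zeta_q=q\,\sup\{s:\ u\in L^q_tB^s_{q,\infty}\}.
$$
Kolmogorov's theory predicts $\zeta_q=q/3$. The $\beta$-model of Frisch, Sulem and Nelkin \cite{FSN} replaces this by a line of smaller slope through the point $(3,1)$. Intermittent solutions with near-critical $L^3$-based regularity were constructed by Novack and Vicol \cite{NV}, by concentration in space. For our solutions, the bound on the singular set determines the exponents exactly.

\begin{corollary}
Let $u$ be given by Theorem \ref{T:main}, with $u^-$ and $u^+$ of different energies. Then
$$
\zeta_q=1+(q-3)\beta\qquad\text{for all }3\leq q<\infty.
$$
\end{corollary}

\begin{proof}
The right hand side equals $qs_q(\beta)$, so the lower bound is part (d) of the theorem. Suppose $q>3$ and $\zeta_q>qs_q(\beta)$. Then $u\in L^q_tB^{s_q(\beta')}_{3,\infty}$ for some $\beta'\in(\beta,\frac13)$. Since $\cH^{\gamma(\beta')}(\Sigma)=0$, Lemma \ref{L:cons} would make the two energies equal. For $q=3$ the same contradiction follows from \cite{CET}.
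\end{proof}

We close with a consequence for the Cauchy problem. Solutions in $L^1_tC^1_x$ with a given datum are unique. Apply Theorem \ref{T:main} with $\beta=0$, taking for $u^-$ the local smooth solution and for $u^+$ various steady shear flows with the same mean. We arrive at the following statement.

\begin{corollary}
Every smooth divergence-free datum on $\T^n$, $n\geq2$, gives rise to infinitely many global weak solutions with the following properties. They are continuous, belong locally in time to $L^1_tC^s_x$ for every $s<1$, and are $C^\infty$ outside a compact set of times of dimension zero.
\end{corollary}

\end{document}
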